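\documentclass[10pt,a4paper]{amsart}
\usepackage{amssymb,amsmath,amsthm,hyperref}

\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\td}{td}
\DeclareMathOperator{\ldim}{ldim}
\DeclareMathOperator{\ecl}{ecl}
\DeclareMathOperator{\cl}{cl}
\DeclareMathOperator{\ini}{in}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\Trop}{Trop}
\DeclareMathOperator{\Log}{Log}
\DeclareMathOperator{\re}{Re}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Cexp}{\C_{\exp}}
\newcommand{\Ctwo}{\C^{(2)}_{\exp}}
\newcommand{\ga}{\mathbb{G}_\mathrm{a}}
\newcommand{\gm}{\mathbb{G}_\mathrm{m}}
\newcommand{\p}{\mathfrak{p}}
\newcommand{\subs}{\subseteq}
\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}
\renewcommand{\phi}{\varphi}
\newcommand{\eps}{\varepsilon}

\newtheorem{prop}{Proposition}[section]
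\newtheorem{cor}[prop]{Corollary}
\newtheorem{theorem}[prop]{Theorem}
\newtheorem{lemma}[prop]{Lemma}
\newtheorem{conj}[prop]{Conjecture}
\newtheorem{fact}[prop]{Fact}
\theoremstyle{definition}
\newtheorem{defn}[prop]{Definition}

\title{Quasiminimality of two-sorted complex exponentiation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The structure consisting of two copies of the complex field, with the exponential map from one to the other, is proved to be quasiminimal. In particular there are $2^{2^{\aleph_0}}$ pairs of field automorphisms $\alpha,\beta$ of $\C$ satisfying $\beta(e^z)=e^{\alpha(z)}$. This is the two-sorted form of Zilber's quasiminimality conjecture. It follows from a case of exponential-algebraic closedness which covers every simple product $X\times W\subs\C^n\times(\C^\times)^n$, in every dimension. The proof locates approximate solutions by a topological argument, and turns them into exact solutions by potential theory and an auxiliary polynomial.
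\end{abstract}

\maketitle

\section{Introduction}

The subject of this paper is the following conjecture.

\begin{conj}[Zilber \cite{Zil97}]\label{qm conj}
The structure $\Cexp=\langle\C;+,\cdot,\exp\rangle$ is quasiminimal.
\end{conj}

As in \cite{Blur}, we take quasiminimality in its strong sense.

\begin{defn}
A structure $M$ is \emph{quasiminimal} if each subset of a sort of $M$ which is invariant under $\Aut(M/A)$, for some countable $A$, is countable or co-countable.
\end{defn}

Two ways of weakening $\Cexp$ have led to theorems. Kirby \cite{Blur} proved quasiminimality when $\exp$ is only given up to a countable dense subgroup of $\C^\times$. Gallinaro and Kirby \cite{GK} proved it for the complex power functions. There the exponential is exact, but its domain is a separate sort which is only a vector space.

In his first paper on pseudo-exponentiation \cite{Zil00}, Zilber considered the structure
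\[\Ctwo=\bigl\langle\, \langle\C;+,\cdot\rangle\xrightarrow{\ \exp\ }\langle\C;+,\cdot\rangle\,\bigr\rangle.\]
It has the exact exponential map and the full field structure on both sides. All that it lacks is the identification of the two sorts. Our main result is the following.

\begin{theorem}\label{qm theorem}
The structure $\Ctwo$ is quasiminimal. It has $2^{2^{\aleph_0}}$ automorphisms, that is, pairs of field automorphisms $\alpha,\beta$ of $\C$ with $\beta(e^z)=e^{\alpha(z)}$ for all $z$.
\end{theorem}

For example, expand the complex field by the sets $\exp(X)$ for all algebraic varieties $X\subs\C^n$. Then every definable subset of $\C$ is countable or co-countable. Complex powers are the case of linear $X$.

Quasiminimality comes from solving equations. Let $G=\ga\times\gm$ and let $\Gamma\subs G(\C)$ be the graph of $\exp$. For a subspace $B\subs\Q^n$, write $x_B$ and $y^B$ for the functions $m\cdot x$ and $y^m$ on $G^n$ with $m\in B\cap\Z^n$.

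\begin{defn}
Let $V\subs G^n$ be irreducible of dimension $n$, with generic point $(x,y)$ over $\C$. Then $V$ is
\begin{itemize}
\item \emph{rotund} if $\td(x_B,y^B/\C)\ge\dim B$ for all $B$;
\item \emph{simple} if $n\ge2$ and this inequality is strict whenever $0<\dim B<n$;
\item \emph{fibrewise rotund} if $\td(x_B/\C)+\td(y^B/\C(x))\ge\dim B$ for all $B$.
\end{itemize}
\end{defn}

The simple varieties are the systems which cannot be solved by first solving a smaller system. Zilber's exponential-algebraic closedness conjecture \cite{Zil05} predicts that they all meet $\Gamma^n$. A rotund product $X\times W$, with $X\subs\ga^n$ and $W\subs\gm^n$, is automatically fibrewise rotund.

\begin{theorem}\label{eac theorem}
If $V\subs G^n$ is simple and fibrewise rotund, then $V\cap\Gamma^n$ is Zariski dense in $V$. In particular this holds for every simple product $X\times W$, and for every simple $V$ whose projection to $\ga^n$ has dimension at most $2$.
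\end{theorem}

The main cases known before are those where the projection to $\ga^n$ is dominant (Brownawell and Masser \cite{BM}, see also \cite{AKM}), where it is a curve (Mantova and Masser \cite{MM}), and where $V=L\times W$ with $L$ linear (Gallinaro \cite{Gal}). These results do not need simplicity. For simple varieties, all three are instances of Theorem~\ref{eac theorem}. We do not prove Conjecture~\ref{qm conj} itself; the last section describes what is missing.

In \cite{Blur} it is enough to solve $y=\theta e^x$ for some $\theta$ in a dense group. We must reach $\theta=1$. We first find a large region in which there are as many solutions as possible, for a value of $\theta$ whose logarithm is small compared with the region. Then we move $\theta$ to $1$ along a line. The solutions can only all be lost if some overdetermined system has many extremely good approximate solutions, and we exclude that without any Diophantine hypothesis.

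Several ideas are borrowed. The use of tropical geometry in this problem follows \cite{Gal}. The choice of scales starts from Langton's semistable reduction argument \cite{Lan}. The deformation of $\theta$ is a version of Ahlfors' length--area method. The auxiliary polynomial is of the kind used in transcendence theory, and in the estimates for subvarieties of codimension two in \cite{NWY}. The deduction of Theorem~\ref{qm theorem} adapts arguments of Zilber \cite{Zil05} and of Bays and Kirby \cite{BK}.

\subsection*{Overview}
Section~\ref{rotund section} collects consequences of the Ax--Schanuel theorem. Section~\ref{scales section} chooses the sizes of the coordinates of the solutions, and Section~\ref{real section} chooses their real parts. Sections~\ref{count section} to~\ref{step section} solve the equations, one size at a time. The main theorems are deduced in Section~\ref{proofs section}, and Section~\ref{remarks section} has some closing remarks.

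\section{Rotundity and the Ax--Schanuel theorem}\label{rotund section}

For $m\in\Z^n$ put $\omega_m=dy^m/y^m-d(m\cdot x)$. We identify the tangent spaces of $\gm^n$ with $\C^n$ by translation.

\begin{lemma}\label{forms}
Let $E=k(x,y)$, with $k$ of characteristic zero and $(x,y)\in G^n(E)$. Let $\rho$ be the dimension of the span of the $\omega_m$ in $\Omega_{E/k}$, and let $B$ consist of those $m$ for which $d(m\cdot x)$ is in this span. Then
\[\td(x_B,y^B/k)\le\dim B-(n-\rho),\]
and $B\ne\Q^n$ unless the $\omega_m$ span $\Omega_{E/k}$.
\end{lemma}
\begin{proof}
The derivations annihilating the $\omega_m$ form a space of dimension $\td(E/k)-\rho$, and are determined by their values on $x$. Their field of constants $C$ contains $x_B$ and $y^B$. Ax's theorem \cite[Theorem~3]{Ax} gives $\td(E/C)\ge n-\dim B+\td(E/k)-\rho$.
\end{proof}

So the $\omega_m$ have rank $n$ on a rotund variety. In particular, a product $X\times W$ of dimension $n$ is rotund if and only if $T_xX\oplus T_yW=\C^n$ for general $x,y$.

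A \emph{leaf} is a germ of a fibre of the map $ye^{-x}$.

\begin{lemma}\label{leaves}
Let $(x,y):N\to G^l$ be a morphism from an irreducible variety, with $\td(x_B,y^B/\C)>\dim B$ for all nonzero $B\subs\Q^l$. Then every leaf in some dense open subset of $N$ is Zariski dense in $N$.
\end{lemma}
\begin{proof}
By generic smoothness we may assume that $N\subs G^l$, and by Lemma~\ref{forms} that the leaves have dimension $\dim N-l$. If a leaf is not dense, some $m\cdot x$ with $m\neq0$ is constant on it by Ax's theorem. So it lies in a proper section of $N$ by an affine hyperplane in $x$. These sections form one algebraic family, of dimension less than $l$ plus that of the leaf. By the uniform Ax--Schanuel theorem \cite[Theorem~4.3]{TEDESV}, $m$ can then be taken from a fixed finite set. For each such $m$, Lemma~\ref{forms} shows that $d(m\cdot x)$ is in the span of the forms $\omega$ only on a proper closed subset.
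\end{proof}

For irreducible $X\subs\ga^n$ and $W\subs\gm^n$, let $a(B)$ and $t(B)$ be the dimensions of their images under $x_B$ and $y^B$, and put $c(B)=\dim B-t(B)$. Rotundity of $X\times W$ says that $a\ge c$. Both $t$ and $c$ are monotone, and $t$ is submodular. As in matroid theory, $B$ is a \emph{flat} if $t(B')>t(B)$ for all $B'\supsetneq B$, and is \emph{cyclic} if $c(B')<c(B)$ for all $B'\subsetneq B$. For $B_0\subs B_1$, let $W_{B_1/B_0}$ be a component of a generic fibre of $y^{B_1}(W)\to y^{B_0}(W)$, regarded as a subvariety of a torus with characters $B_1/B_0$.

\begin{fact}[Weak Zilber--Pink \cite{Poi,Zil02}]\label{wzp}
There is a finite set $\mathcal B$ of subspaces with the following property. Let $Y$ be a component of a fibre of some $y^B$ on $W$, and let $B_Y$ be the space of characters constant on $Y$. Then there are $B'\in\mathcal B$ with $B'\subs B_Y$, and a component $Y'\supseteq Y$ of a fibre of $y^{B'}$, such that $\dim Y=\dim Y'-\dim(B_Y/B')$.
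\end{fact}

\begin{lemma}\label{flats}\
\begin{enumerate}
\item On some dense open $W^\circ\subs W$, every fibre of every $y^B$ has dimension $\dim W-t(B)$.
\item There are only finitely many cyclic flats.
\item Each $B$ lies in a flat $\bar B$ containing a cyclic flat $B^*$ with $c(B^*)=c(B)+\dim(\bar B/B)$. So if $a(B)<c(B)$ then $a(B^*)<c(B^*)$.
\item The cyclic flats of a product are the direct sums of cyclic flats of the factors.
\item If $B_0\subs B_1$ are cyclic flats, then $0$ and $B_1/B_0$ are cyclic flats of $W_{B_1/B_0}$, and every cyclic flat of $W_{B_1/B_0}$ lifts to one of $W$.
\end{enumerate}
\end{lemma}
\begin{proof}
(1) Choose $W^\circ$ so that this holds for the members of $\mathcal B$. If $Y$ meets $W^\circ$ then $\dim Y=\dim W-t(B')-\dim(B_Y/B')\le\dim W-t(B)$.

(2) For a flat $B$ and a generic fibre we have $B_Y=B$, so $c(B')=c(B)$. If $B$ is cyclic, then $B=B'\in\mathcal B$.

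(3) Let $\bar B$ be the largest space containing $B$ with the same $t$, and $B^*$ the smallest subspace of $\bar B$ with the same $c$ as $\bar B$.

(4) Multiplying one factor by $2$ preserves the tangent spaces, hence $t$. By (2), some power of this map fixes each cyclic flat, which therefore splits. The rest is immediate.

(5) The first claim follows from the definitions. Let $B/B_0$ be a cyclic flat. If $t(B+\Q m)=t(B)$, then $m\in B_1$, and so $m\in B$. If $B'\subs B$ and $c(B')=c(B)$, then $c(B'\cap B_0)=c(B_0)$ by submodularity. So $B'\supseteq B_0$, and $B'=B$.
\end{proof}

\section{The choice of scales}\label{scales section}

The asymptotic cone of $X$ need not form a rotund product with $W$, as the parabola shows. We repair this by letting different coordinates grow at different rates.

A \emph{weighting} $w$ is a flag $0=\Lambda_0\subset\dots\subset\Lambda_s=\Q^n$ with rational weights $w_1<\dots<w_s$. In coordinates $x=(x_1,\dots,x_s)$ adapted to the flag, $R^w$ multiplies the block $x_j$ by $R^{w_j}$. Let $\F$ be the field of Puiseux series in $1/R$, with valuation ring $O$. For $X$ defined over $\F$, let $\ini_wX$ be the reduction of $R^{-w}X$. Put $W^w=\prod_jW_{\Lambda_j/\Lambda_{j-1}}$.

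For any $B$, the values of $a$ on $\ini_wX$ and of $t$ on $W^w$ at the associated graded space $\gr B$ are at most $a(B)$ and $t(B)$. Hence
\begin{equation}\label{semicont}
\text{if $X_0\times W^w$ is rotund for a component $X_0$ of $\ini_wX$, then so is $X\times W$.}
\end{equation}

\begin{prop}\label{scales}
Suppose $X\times W$ is rotund of dimension $n$, and $\Q^n$ is cyclic. Then there are a weighting $w$ with positive weights and a component $X_0$ of $\ini_wX$ such that $X_0\times W^w$ is rotund.
\end{prop}
\begin{proof}
Write $W=W'\times\{\text{point}\}$, with no nontrivial character constant on $W'$. Call $w$ \emph{admissible} if it is the product of a weighting whose flag consists of cyclic flats of $W'$ with a single weight on the last factor. Only finitely many flags occur. By Lemma~\ref{flats}, $W^w$ satisfies the same hypotheses as $W$, and if $w'$ is admissible for $W^w$ then $w+\eps w'$ is admissible for $W$ for small $\eps>0$. We find an admissible $w$.

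Let $p\in X(\F)$ be a smooth point whose tangent space $L$ is complementary to a general $T_yW$. Let $\mathcal S_p$ be the set of admissible $w$ such that some component of $\ini_w(X-p)$ forms a rotund product with $W^w$. Initial degenerations are constant on the cells of a finite rational polyhedral complex, and $\ini_{w+\eps w'}=\ini_{w'}\ini_w$ for small $\eps>0$ \cite[Chapter~2]{MS}. So by \eqref{semicont}, $\mathcal S_p$ is a finite union of closed polyhedra.

\emph{The set $\mathcal S_p$ is nonempty.} Work over a discretely valued subfield containing $p$, with value group $\frac1q\Z$, and take weights in this group. Let $v(w)$ be the degree in $R$ of the determinant of the lattice $L\cap R^wO^n$, relative to a fixed basis of $L$. The corresponding degree for the image of $R^wO^n$ in $\F^n/T_yW$ is
\[D(w)=\sum_jw_j\bigl(c(\Lambda_j)-c(\Lambda_{j-1})\bigr).\]
So $v-D$ is bounded above; choose $w$ to maximize it. If $\ini_wL\times W^w$ is not rotund, it has a cyclic flat $B$ with $a(B)<c(B)$. Raise the weights of the characters outside $B$ by $1/q$. The result is admissible. With $d=\dim X$, the function $v$ increases by $(d-a(B))/q$ and $D$ by $(d-c(B))/q$, a contradiction. Lowering all the weights by a large constant makes $\ini_w(X-p)=\ini_wL$, and then $w\in\mathcal S_p$.

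\emph{An extremal counterexample.} Write $W'$, up to isogeny, as a product of as many factors as possible. Let $\mathcal G$ be the group generated by the translations of $\C^n$ and by scalings of these factors and of the last factor. Suppose the proposition fails for this $n$. Take a counterexample with the greatest number of factors and, subject to that, with the stabilizer of $X$ in $\mathcal G$ of greatest dimension. After translating $X$, the identity component of this stabilizer is $H\ltimes N$, with $H$ a torus of scalings and $N$ a vector space.

Fix a general $y\in W$. Then $H$ acts on $E=\C^n/(N+T_yW)$, and $X\to E$ is dominant. Choose $p$ so that all coordinates of its image in an eigenbasis of $E$ have positive degree. If all the weights of $w$ are large then $\ini_w(X-p)=\ini_wX$. So the least weight is bounded on $\mathcal S_p$, and attains its maximum at some $w$. The corresponding pair $(X_0,W^w)$ is again a counterexample, since otherwise some $w+\eps w'$ with $w'$ positive would lie in $\mathcal S_p$.

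By extremality $W^w$ has no more factors than $W$. So $w$ is constant on each factor, and $g(x)=p+R^wx$ lies in $\mathcal G(\F)$. The reduction of $g^{-1}X$ in the Chow variety of $\mathbb P^n$ lies in the closure of the orbit of $X$. It lies in the orbit itself, since otherwise $X_0$ would have a larger stabilizer. Therefore $g\in(H\ltimes N)(\F)\,\mathcal G(O)$.

It follows that $R^w\in H(\F)$ and, as $g(0)=p$, that $R^w$ has only positive weights on $E$. Write $\C^n=C^+\oplus C^-$, where $C^+$ is the sum of the factors of positive weight. Then $(N\cap C^-)+(T_yW\cap C^-)=C^-$. Let $w'$ be $w$ with the weights on $C^-$ replaced by $1$. For $x\in X(\C)$ and $u\in N\cap C^-$ we have $R^wx+Ru\in X$. So $\ini_{w'}X$ contains the product of the projection of $X$ to $C^+$ with $N\cap C^-$. This product dominates $\C^n/T_yW$, so it is a component forming a rotund product with $W$. This is a contradiction.
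\end{proof}

\section{The use of topology to find real parts}\label{real section}

Let $\Log y=(\log|y_i|)_i$. The tropical variety $\Trop W$ is the asymptotic cone of $\Log W$. It is a finite union of closed rational polyhedral cones of dimension $\dim W$, its \emph{maximal cones}. Equivalently, it consists of the vectors $\Log y$ for non-archimedean seminorms on the coordinate ring which are trivial on the base field \cite{MS}.

\begin{prop}\label{real parts}
Let $X\times W$ be rotund of dimension $n\ge2$. Then there is a maximal cone $\sigma$ of $\Trop W$ such that $X\to\C^n/\C\sigma$ is dominant and $\{x\in X:\re x\in\sigma\}$ is Zariski dense in $X$.
\end{prop}

We use two results on perverse sheaves, with complex coefficients.

\begin{fact}\label{perverse}\
\begin{enumerate}
\item \cite[Th\'eor\`eme~5.5]{Bry} The Radon transform of a perverse sheaf on $\mathbb P^b$, shifted by $b-1$, has constant perverse cohomology sheaves in all nonzero degrees.
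\item \cite{GL,LMW} If $\mathcal P$ is perverse on a torus $T$, then $H^i_c(T,\mathcal P\otimes\chi)=0$ for $i\neq0$ and all rank one local systems $\chi$ outside a proper Zariski closed set.
\end{enumerate}
\end{fact}

\begin{proof}[Proof of Proposition~\ref{real parts}]
Take $W^\circ$ smooth and as in Lemma~\ref{flats}(1), with a compactification whose boundary has simple normal crossings. Then $W^\circ$ is a compact manifold with corners with a collar $[0,\infty)$ attached for each boundary component. Let $\rho_i$ be the collar coordinates, extended by zero, and let $v_i\in\Z^n$ be the orders of pole of $y$. The map $\pi=\sum\rho_iv_i$ takes values in $\Trop W$ and is at bounded distance from $\Log$. For a smooth dense open $U\subs X$, define
\[h:U\times W^\circ\to\R^n,\qquad h(x,y)=\re x-\pi(y).\]
We first show that \emph{the image under $h$ of some compact set contains a neighbourhood of $0$.}

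Let $I\subs U\times W^\circ\times S^{n-1}$ be the closed set where $\ell\cdot h\ge0$, and let $I_\ell$ be its fibre over $\ell\in S^{n-1}$. Rescaling the collars shows that the sets $\{0<\ell\cdot\pi\le\tau\}$ and $\{\ell\cdot\pi\le-\tau\}$, for $\tau>0$, are products with a half-open interval. They have no compactly supported cohomology. Hence
\begin{equation}\label{kunneth}
H_c^*(I_\ell)=H_c^*\bigl(U\cap\{\re\ell\cdot x\ge0\}\bigr)\otimes H_c^*\bigl(\{\ell\cdot\pi\le0\}\bigr).
\end{equation}
Divide $\R^n$ into finitely many relatively open cones by the signs of the $\ell\cdot v_i$. Fix one, let $B$ be its rational span, and put $b=\dim B$. Shrink $U$ so that the fibres of $x_B$ on it all have the same dimension. Put
\[k_1=2\dim X-a(B),\qquad k_2=2\dim W-t(B).\]
The direct images with compact support of the constant sheaves under $x_B$ and $y^B$ lie in perverse degrees at most $k_1$ and $k_2$. Rotundity gives $k_1+k_2\le2n-b$.

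The second factor of \eqref{kunneth} vanishes above degree $k_2$. Indeed it depends only on the signs, so we may take $\ell$ integral and general in its cone. By Fact~\ref{perverse}(2), the cohomology $H^i_c$ of $W^\circ$, twisted by a general character pulled back along $y^\ell$, vanishes for $i>k_2$. So the perverse cohomology sheaves of $(y^\ell)_!\C$ in degrees above $k_2$ have Euler characteristic zero, and are shifted local systems on $\gm$. On a closed punctured disc, a local system has $H^*_c=0$, and a perverse sheaf has $H_c^i=0$ for $i>0$. Thus $H_c^i(\{|y^\ell|\le\tau\})=0$ for $i>k_2$. For large $\tau$ this set lies between two sets $\{\ell\cdot\pi\le\tau'\}$ with $\tau'\ge0$, and restriction between those is an isomorphism. This proves the claim.

The first factor of \eqref{kunneth} is nonzero in degree $i$ only for $\ell$ in an algebraic subset of $B\otimes\C$ of dimension at most $k_1+b-i$. To see this, consider the complex whose stalk at $(\ell,\tau)$ is $H_c^*(U\cap\{\ell\cdot x=\tau\})$. By Fact~\ref{perverse}(1), after discarding constant sheaves, its cohomology sheaf $\mathcal H^q$ has support of dimension at most $k_1+b-q$. Constant sheaves contribute nothing on the closed half-plane $\re\tau\ge0$. A contribution in degree $i$ requires $\mathcal H^i$ to be nonzero for some $\tau$, or $\mathcal H^{i-1}$ to be nonzero for general $\tau$. Either condition gives the stated bound.

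So $H^i_c(I_\ell)\ne0$ only on a subset of $S^{n-1}$ of dimension at most $2n-1-i$, and the Leray spectral sequence gives $H_c^{2n}(I)=0$. By duality, the cycle $\{\text{point}\}\times S^{n-1}$ is homologous to a cycle in the complement of $I$. On that cycle $\ell\cdot h<0$, so $h/|h|$ is homotopic to $-\ell$ and has degree $\pm1$. Its projection to $U\times W^\circ$ bounds a compact chain, and the image of this chain contains a neighbourhood of $0$.

It remains to avoid the \emph{degenerate} cones $\sigma$, those for which the closure $X_\sigma$ of the image of $X$ in $\C^n/\C\sigma$ is proper. Choose $u\in\R^n$ not tangent to any such $X_\sigma$ at a general point. Shrink $U$ so that it maps to smooth points of $X_\sigma$ where $u$ is not tangent, and so that it avoids $-\overline{X_\sigma}$ unless $X_\sigma=-\overline{X_\sigma}$. Here the bar is complex conjugation. By the first part there are $x_i\to x\in U$ and nonzero $\eps_i\to0$ with $\re x_i-\eps_iu$ in a fixed maximal cone $\sigma$. So $\re x\in\sigma$.

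If $\sigma$ were degenerate, the image of $x$ would lie on $-\overline{X_\sigma}$, so $X_\sigma=-\overline{X_\sigma}$. Then $x_i$ and $x_i-2\eps_iu$ would both map into $X_\sigma$, making $u$ tangent. So $\sigma$ is not degenerate. As $U$ can be arbitrarily small and there are finitely many cones, we are done.
\end{proof}

From now until the end of Section~\ref{step section}, $V$ is simple and fibrewise rotund. Let $X$ be the closure of its projection to $\ga^n$, let $d=\dim X$, and let $W$ be a component of a generic fibre of $V\to X$. Then $X\times W$ is rotund. Simplicity gives
\begin{equation}\label{c<d}
c(B)<d\quad\text{for } 0<\dim B<n,
\end{equation}
so Proposition~\ref{scales} applies. Take integral coordinates adapted to its flag. Let $V_j$ be the closure of the projection of $V$ to the coordinates $(x,y_{\le j})$, so that $V_0=X$ and $V_s=V$.

Apply Proposition~\ref{real parts} to $X_0\times W^w$. The resulting cone is a product. So we can split each block as $x_j=(x_j',x_j'')$, with $t_j$ and $c_j$ coordinates, in such a way that the tropical variety of the generic fibre of $V_j\to V_{j-1}$ has a maximal cone $\sigma_j\times\{0\}\subs\R^{t_j}\times\R^{c_j}$, and these are the factors. We have $\sum c_j=d$.

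\begin{cor}\label{ball}
Let $U_0\subs X$ be dense, open and affine. For large $R$ there are holomorphic maps $z\mapsto x(z)$ from the ball $|z|<2$ in $\prod\C^{c_j}$ to $U_0$, and numbers $r_j=\mathrm{const}\cdot R^{w_j}$, such that:
\begin{enumerate}
\item $x_j''/r_j-z_j$ is a fixed imaginary vector;
\item $x_j'/r_j$ converges uniformly as $R\to\infty$, to a map whose real part lies in $\sigma_j$ when $z$ is imaginary;
\item each regular function on $U_0$ is bounded on the ball by a power of $R$.
\end{enumerate}
\end{cor}
\begin{proof}
The set in Proposition~\ref{real parts} maps under $x''$ onto a Zariski dense semialgebraic subset of $i\R^d$. So it contains a continuous section over an open subset of $i\R^d$. Consider the family $R^{-w}X$, with parameter $\tau=R^{-1/q}$. For suitable $q$, its normalization has local coordinates $(x'',\tau)$ at the points over a general point of $X_0$. A function defining the complement of $U_0$ is a power of $\tau$ times a unit there. Choose such a point on the section, then translate and rescale $x''$.
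\end{proof}

\section{Counting solutions}\label{count section}

\subsection{The inductive statement}
For $B\subs\Lambda_j$, the number $t(B)$ is at least the rank of $\gr B$ on the span of $\prod\sigma_i$. The elements of $\gr B$ which vanish on this span are linear forms in $x''_{\le j}$. By Corollary~\ref{ball}, lifts to $B$ of a basis of them are algebraically independent over $x''_{>j}$. So $\td(x_B,y^B/\C(x''_{>j}))\ge\dim B$. By Lemma~\ref{forms}, the functions
\begin{equation}\label{coords}
y_{\le j}e^{-x_{\le j}},\quad x''_{>j}
\end{equation}
are local coordinates at a general point of $V_j$.

Choose polynomials $G_j(x,y_{\le j})$, divisible by $G_{j-1}$ and by the coordinates $y_{\le j}$, such that $U_j=V_j\cap\{G_j\ne0\}$ is nonempty and has these properties.
\begin{itemize}
\item It is smooth, with local coordinates \eqref{coords} everywhere.
\item For $j>0$ it is cut out transversally in $(U_{j-1}\times\gm^{t_j+c_j})\cap\{G_j\neq0\}$ by a tuple $f_j$ of $c_j$ polynomials.
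\item For $j<s$ all its leaves are Zariski dense. This is possible by Lemma~\ref{leaves}.
\end{itemize}
We may take $U_s$ inside any given dense open subset of $V$. Let $k$ be a countable algebraically closed field of definition for these data.

We work in an $\aleph_1$-saturated nonstandard extension and take $R$ infinite. Constants and $O(\cdot)$ bounds are standard, and $o(\cdot)$ denotes an infinitesimal multiple. ``Almost every'' refers to Loeb measure. Recall that a Loeb measurable set contains internal subsets of nearly the same measure. Put $r_0=\log R$, so that $r_{j-1}=o(r_j)$, and
\[D_j=r_1^{c_1}\cdots r_j^{c_j},\qquad e_j=c_{j+1}+\dots+c_s.\]
Define
\[Y_j=\{z:|z|<1,\ (x(z),e^{x_{\le j}(z)})\in U_j\}.\]
This is a complex manifold with local coordinates $z_{>j}$. Let $\mu_j$ be the pullback of Lebesgue measure under $z_{>j}$. The functions
\[\psi_0=(1-|z|^2)^{-1},\qquad\psi_j=\psi_{j-1}+r_j^{-1}\log(1+|G_j|^{-2})\]
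are plurisubharmonic exhaustions of the $Y_j$.

\begin{prop}\label{induction}
For each $j\le s$ there are standard $A,\kappa>0$ such that, for every standard $\eps>0$ and all sufficiently small standard $\delta>0$,
\[\mu_j\{z\in Y_j:\psi_j<A,\ |\re z|<\eps,\ |\re z_{>j}|<\delta\}\ \ge\ \kappa\,\delta^{e_j}D_j.\]
\end{prop}

This is clear for $j=0$. For $j=s$ it says that $U_s$ meets $\Gamma^n$. The induction step is in Section~\ref{step section}.

\subsection{Upper bounds}
Fix $j\ge1$, put $r=r_j$, and take $b\in\C^{e_j}$ and $\theta_0\in\gm^{t_j+c_j}$ with $|\theta_0|\le e^r$. Put $\theta(\zeta)=1+\zeta(\theta_0-1)$, and
\[Z=\{(z,\zeta)\in Y_{j-1}\times\C:\ z_{>j}=b,\ (x,e^{x_{<j}},\theta(\zeta)e^{x_j})\in U_j\}.\]
By \eqref{coords} this is a Riemann surface with local coordinate $\zeta$. Its points with $\zeta=0$ are the points of $Y_j$ over $b$. It has the subharmonic exhaustion
\[\Psi=\psi_{j-1}+r^{-1}\log(1+|\zeta|^2)+r^{-1}\log(1+|G_j|^{-2}).\]

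Where $\psi_j$ or $\Psi$ is bounded by a standard number, every regular function on $U_j$ is at most $e^{O(r)}$. This includes the inverses of the relevant Jacobians. So the implicit function theorem gives charts of radius $e^{-O(r)}$, in which the derivatives of the functions involved are at most $e^{O(r)}$.

For a manifold $Y$ of dimension $e$ with a plurisubharmonic exhaustion $\psi$, put $m_A(Y)=\int_{\psi<A}(dd^c\psi)^e$. If $\phi_1,\dots,\phi_e$ are continuous and plurisubharmonic, with $|\phi_i|\le1$ where $\psi<A+1$, then
\begin{equation}\label{cln}
\int_{\psi<A}dd^c\phi_1\wedge\dots\wedge dd^c\phi_e\le4^e\,m_{A+1}(Y).
\end{equation}
This is the Chern--Levine--Nirenberg inequality: replace $\phi_i$ by $\max(\phi_i,4(\psi-A)-2)$ and apply Stokes' theorem.

\begin{lemma}\label{volume}
For standard $A$ we have $m_A(Y_j)=O(D_j)$, and the same holds for each slice of $Y_j$ on which $z_{>i}$ is constant, $i\ge j$. Also $m_A(Z)=O(D_j/r)$, and each fibre of $\zeta$ has $O(D_j)$ points with $\Psi<A$. The constants do not depend on the slice or on $\theta_0$.
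\end{lemma}
\begin{proof}
We use induction on $j$. Each manifold $Y^+$ in the statement is cut out by $f_j=0$, $G_j\ne0$ in a manifold $Y$, which is a slice of $Y_{j-1}$ or, for $Z$, the product of a slice with $\C$. We have $m_A(Y)=O(D_{j-1})$ in the first case and $O(D_{j-1}/r)$ in the second. Write $\psi$ and $\psi^+$ for the exhaustions.

Let $\eta=e^{-Cr}$ with $C$ large. For $|\tau|\le\eta$, moving $f_j$ from $0$ to $\tau$ with $z_{>j}$ and $\zeta$ fixed embeds $Y^+\cap\{\psi^+<A\}$ in $\{f_j=\tau,\ \psi^+<A+1\}$. The form $dd^c\psi^+$ is at least $e^{-O(r)}$ times the Euclidean form, so this changes volumes by a factor of at most $2$. Averaging over $\tau$ bounds $m_A(Y^+)$ by a constant times
\[\int_{Y\cap\{\psi<A+1\}}\bigl(dd^c\log(|f_j|^2+\eta^2)\bigr)^{c_j}\wedge\bigl(dd^c(\psi+r^{-1}\log(1+|G_j|^2))\bigr)^{\dim Y^+}.\]
The two potentials are $O(r)$ and $O(1)$. Now apply \eqref{cln}.
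\end{proof}

\subsection{Generic points}
The numbers of modulus at most $e^{o(r)}$ form a valuation ring. Its \emph{units} are those with $\log|\cdot|=o(r)$. We call the elements of its maximal ideal \emph{small}: they have modulus at most $e^{-\beta r}$ for some standard $\beta>0$. Put $F=k(V_{j-1})$.

\begin{lemma}\label{generic}
Almost every point of $Y_{j-1}\cap\{\psi_{j-1}<A\}$, for the measure $\mu_{j-1}/D_{j-1}$, has the following properties.
\begin{enumerate}
\item For every nonzero $P=\sum P_my_j^m$ with coefficients in $F$,
\[\log|P(e^{x_j})|=\max_{P_m\ne0}\re(m\cdot x_j)+o(r).\]
In particular the nonzero elements of $F$ are units.
\item In the coordinates $z_{\ge j}$ we have $\partial z/\partial z_j=O(1)$, and $\partial\log\gamma/\partial z_j=o(r)$ for every branch of every nonzero $\gamma$ algebraic over $F$.
\end{enumerate}
\end{lemma}
\begin{proof}
There are countably many conditions, so we treat them one at a time.

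(1) Divide the set into sheets over cubes of side $e^{-Cr_{j-1}}$ in the coordinates $z_{\ge j}$. For large $C$ each sheet extends over a much larger cube, on which $x_j$ varies by at most $1$.

Let $P\neq 0$ be regular on $U_{j-1}$. Since the leaves are dense, its derivatives along them generate the unit ideal. By Cauchy's estimates, the supremum of $\log|P|$ is $O(r_{j-1})$ in absolute value, on the sheet and on its extension. By plurisubharmonicity the mean of $\bigl|\log|P|\bigr|$ on the sheet is $o(r)$. This proves (1) for $P\in F$.

In general, extend the derivations along the leaves by $\partial y_j^m=y_j^m\,\partial(m\cdot x_j)$. An $F$-subspace stable under them is spanned by monomials. Otherwise an element of minimal support would give $g\in F^\times$ and $m\ne0$ with $\partial g=g\,\partial(m\cdot x_j)$. The coordinates $x$ are $\Q$-linearly independent modulo constants on a leaf, by simplicity, so Ax's theorem would give $\dim V_{j-1}\ge\dim\Lambda_{j-1}+1+e_{j-1}$, which is false.

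So each monomial of $P$ is an $F$-linear combination of derivatives of $P$. Evaluate at a point of the sheet where the coefficients are units. Then $P$, divided by its largest monomial, has a derivative of size at least $e^{-o(r)}$. We conclude as before.

(2) By Lemma~\ref{volume} the Euclidean volume is $O(D_{j-1})$. So the density of $\mu_{j-1}$ with respect to it is non-infinitesimal $\mu_{j-1}$-almost everywhere, which gives the first claim. For the second we may assume $\gamma$ integral over the coordinate ring of $U_{j-1}$. For standard $\eta>0$, the sum over the branches of $\max(r^{-1}\log|\gamma|+\eta,0)^2$ is plurisubharmonic and $O(\eta^2)$. By \eqref{cln}, the integral of $|r^{-1}d\log\gamma|^2$ over the set where $|\gamma|>e^{-\eta r}$ is $O(\eta^2D_{j-1})$. By (1), $\gamma$ is a unit almost everywhere. Let $\eta$ tend to $0$.
\end{proof}

\begin{lemma}\label{abhyankar}
Let $N$ be an irreducible variety over $k$ and $q$ a transcendence basis of $k(N)$. Suppose that at a nonstandard point of $N$ some of the $q_i$ are units with algebraically independent residues over $k$, and for the others the numbers $r^{-1}\log|q_i|$ are finite with $\Q$-linearly independent standard parts. Then for each standard $\beta>0$, $\log q$ is a coordinate on a polydisc of radius $e^{-\beta r}$ about the point. For every nonzero $f\in k(N)$, all derivatives of $\log f$ of positive standard order are at most $e^{o(r)}$ there.
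\end{lemma}
\begin{proof}
A nonzero polynomial in $q$ over $k$ has the size of its largest monomial up to a unit, throughout the polydisc. So $N$ is unramified over the polydisc, and the minimal polynomial of $f$ shows that $\log|f|$ is pluriharmonic and $O(r)$. Its derivatives of order $i$ are $O(re^{i\beta r})$ on half the polydisc, and $\beta$ is arbitrary.
\end{proof}

In particular the derivations $\partial/\partial\log q_i$ of $k(N)$ preserve the valuation ring and its maximal ideal.

\section{A Schanuel property for harmonic measure}\label{schanuel section}

Let $\Omega\subs Z\cap\{\Psi<A\}$ be open and let $K\subs\Omega$ be compact and nonempty, both with smooth boundary. Suppose every point of $K$ satisfies Lemma~\ref{generic}(1). Let $g$ be the continuous function which is $1$ on $K$, is $0$ outside $\Omega$, and is harmonic in between. Then $dd^cg=\nu-\nu_K$, for positive measures $\nu$ on $\partial\Omega$ and $\nu_K$ on $K$. Their common mass is the energy $\int dg\wedge d^cg$. For $u$ subharmonic near $\overline\Omega$,
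\begin{equation}\label{jensen}
\int u\,d\nu-\int u\,d\nu_K=\int g\,dd^cu\ge0.
\end{equation}
This inequality will play the part of Liouville's inequality in a transcendence proof. Put $k'=k(x''_{>j})\subs F$. Its elements are constant on $Z$.

\begin{prop}\label{schanuel}
At almost every point for the normalized measure $\nu$, the nonzero elements of $F$ are units, and the following holds. If $B\subs\Lambda_j$ and the numbers $e^{x_B}$ are units, then the residues of $x_B,e^{x_B}$ have transcendence degree at least $\dim B$ over $k'$.
\end{prop}
\begin{proof}
If $f\neq0$ is regular on $U_{j-1}$, then $\log|f|\le o(r)$ on $\overline\Omega$ and $\log|f|\ge-o(r)$ on $K$. So \eqref{jensen} gives the first claim.

Suppose the second claim fails at a point, and take a minimal $B$ for which it fails. Put $B'=B\cap\Lambda_{j-1}$ and $F_B=k'(x_B,y^{B'})\subs F$. Let $v=(v_1,\dots,v_l)$ be characters completing a basis of $B'\cap\Z^n$ to one of $B\cap\Z^n$. Throughout this proof characters are evaluated at $y=e^x$. Let $\p\subs F_B[v^{\pm1}]$ be the prime ideal of elements with small value, and $S$ its variety over $F_B$. For some rational $\beta>0$, fixed generators of $\p$ are at most $e^{-\beta r}$.

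There are countably many possibilities for $B,\p,\beta$. So it suffices to show that an internal set $E$ of points with the same data, all satisfying the first claim, is null.

\emph{The auxiliary polynomial.} By \eqref{coords}, the $\omega_m$ with $m\in B'$ have rank $\dim B'$ over $k'$. Put $e=\td(F_B/k')-\dim B'$. There are $e$ coordinates $\tau$ among the $x_B$, and dual commuting derivations $\partial_1,\dots,\partial_e$ of $F_B[v^{\pm1}]$ over $k'$, which annihilate $\omega_m$ for all $m\in B$. The failure of the claim says that
\[e+\dim S<l.\]

The polynomials whose derivatives of order less than $i$ all lie in $\p$ form an ideal. On this ideal the derivatives of order $i$ are $F_B$-linear modulo $\p$. The derivations do not raise the degree in $v$. So, on polynomials of degree at most $q$, vanishing to order $2M$ in this sense imposes $O(M^eq^{\dim S})$ linear conditions. Fix an integer $N>1$ and put $M=Nq$. For large standard $q$ there is a nonzero solution $P$. Let $P_1,P_2,\dots$ be its derivatives of order less than $M$, including $P$ itself.

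\emph{A zero estimate.} Expand the $P_i$ as Taylor series in $\tau$, over the function field of $S$. We claim that the origin is an isolated common zero. Otherwise they vanish on a formal curve. Let $S'\supseteq S$ be its Zariski closure. Differentiation along the curve shows that the $\omega_m$, $m\in B$, do not span the differentials of $S'$ over $k'$.

If these forms had rank $\dim B$ on $S'$, the $\partial_i$ would span the normal space of $S'$. Then $P$ would have multiplicity at least $M>q$ along $S'$, which is impossible. So Lemma~\ref{forms} gives a proper subspace of $B$ for which the inequality fails on $S'$, and hence on $S$. This contradicts minimality. The claim follows, so for some standard $M'\ge M$ the $P_i$ generate all monomials of degree $M'$ in $\tau$.

Minimality and Lemma~\ref{forms} also show that the $\omega_m$ span the differentials of $S$. So the Taylor series of the elements of $\p$ generate the ideal $(\tau)$.

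\emph{A subharmonic function.} Multiply each $P_i$ by an element of $F_B^\times$ to make its coefficients regular on $U_{j-1}$. Put $\phi=r^{-1}\log\max|P_i|$. Since $x_{\le j}=O(r)$, there is $C$, independent of $N$ and $q$, with $\phi\le Cq$ on $\overline\Omega$ and $\phi\ge-Cq$ on $K$.

Let $\xi$ be the value at a point of $E$ of a basis of the functions $x_B$, and put $\lambda=r^{-1}\log|x_B-\xi|$ on $Z$. Fix a standard $h$ with $0<h<\beta/8M'$. By Lemma~\ref{abhyankar} applied to $F_B$, the points with $\lambda\le-h/2$ lie over one chart with coordinates $\tau$. In this chart the derivatives of $x_B$, of $v$ and of the $P_i$ are at most $e^{o(r)}$. Taylor's formula and the statements about formal series give
\[\phi\le-\beta+o(1)\ \text{ where }\lambda=-\beta/M,\qquad\phi\ge-M'h-o(1)\ \text{ where }\lambda=-h.\]
They also show that any point of $E$ with $\lambda\le-h/2$ has $\lambda\le-\beta+o(1)$. So we can choose centres $\xi$ such that the sets $\{\lambda\le-h\}$ are disjoint and every point of $E$ has $\lambda\le-\beta+o(1)$ for one of them.

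On these sets the $v_i$ are units and the elements of $\p$ are small. As $\p\ne0$, the sets miss $K$, by Lemma~\ref{generic}(1).

Put $\ell=M\lambda/2-\beta/4$. Define $u$ to be $\ell$ where $\lambda\le-\beta/M$, to be $\max(\ell,\phi)$ where $-\beta/M\le\lambda\le-h$, and to be $\phi$ outside all these sets. We have $\ell>\phi$ on the inner boundary and $\ell<\phi$ on the outer one. So $u$ is subharmonic, and we may truncate it below at $-M\beta$. Now $u\le Cq$ on $\overline\Omega$, $u\ge-Cq$ on $K$, and $u\le-M\beta/2$ on $E$. By \eqref{jensen} the normalized measure of $E$ is at most $4C/N\beta$. Since $N$ is arbitrary, $E$ is null.
\end{proof}

\begin{cor}\label{discs}
Let $\beta>0$ be standard, and suppose $|\theta(\zeta)-1|\le e^{-3\beta r}$ for $|\zeta|\le\eta$. If a component of $Z\cap\{|\zeta|<\eta\}$ contains a point of $\overline\Omega$ satisfying the conclusion of Proposition~\ref{schanuel}, then $\zeta$ maps it isomorphically onto the disc, and $z$ and $\Psi$ vary infinitesimally on it.
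\end{cor}
\begin{proof}
Consider the corresponding point $(x,y)$ of $V_j$. Let $B\subs\Lambda_j$ be the space of characters which are units there. Their residues are those of $e^{x_B}$. Take the functions $x''_{>j}$, then $\dim B$ of the functions $x_B,y^B$ with residues independent over $k'$, and then a basis of characters modulo $B$. This gives $\dim V_j$ functions $q$, to which Lemma~\ref{abhyankar} applies.

The residue field is algebraic over the residues of the first two groups. So the derivations dual to the third group induce zero on it. By Proposition~\ref{schanuel} and Lemma~\ref{forms}, the $\omega_m$ with $m\in B$ have rank $\dim B$ over $k'$ in the residue field. Hence, with $x''_{>j}$ fixed, the Jacobian matrix of $\log y_{\le j}-x_{\le j}$ in the coordinates $\log q$ reduces to an invertible block triangular matrix.

By the inverse function theorem, this map is injective on the polydisc of radius $e^{-\beta r}$, and its image contains the ball of radius $e^{-2\beta r}$ about its central value. The component is therefore a graph inside this polydisc. Lemma~\ref{abhyankar} bounds the variation of $z$ and $\Psi$.
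\end{proof}

\section{From approximate to exact solutions}\label{step section}

\begin{proof}[Proof of Proposition~\ref{induction}]
Assume the statement for $j-1$, with constants $A,\kappa$. Given $\eps<1$, we will choose a much smaller standard $\eps_1$. Let $\delta\le\eps_1$ be small enough for the statement for $j-1$ and $\eps_1$. The constants $A_1$, $C_i$ and $\kappa_i>0$ below do not depend on $\eps$, $\eps_1$ or $\delta$.

\emph{Step 1: solutions for some $\theta_0$.} Let $z$ be a point of the set given by the induction hypothesis which satisfies Lemma~\ref{generic}. By Corollary~\ref{ball}, $\re x_j'/r$ is within $C_0\eps_1$ of $\sigma_j$. Fix a vector $v$ such that the ball of radius $C_0+2$ about it lies in $\sigma_j$. Take $\theta'\in\gm^{t_j}$ with $|r^{-1}\Log\theta'-\eps_1v|<\delta$, and put $y'=\theta'e^{x_j'}$.

For almost every $\theta'$, the standard part of $r^{-1}\Log y'$ is a point of $\sigma_j$ with $\Q$-linearly independent coordinates. By the choice of $\sigma_j$, the resulting valuation of $F(y')$ has an extension to the finite extension $k(V_j)$ in which the coordinates $y''$ are units. Every extension is induced by an embedding into our algebraically closed valued field. So there is a point of $V_j$ over $(z,y')$ at which the $y''$ are units. At this point $\log|G_j|=O(r)$, with a constant determined by the minimal polynomial of $G_j$ over $F(y')$.

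Each coordinate of $y''$ differs by a small amount from an element algebraic over $F$. By Lemmas~\ref{abhyankar} and~\ref{generic}(2), $\partial\log y''/\partial\log y'$ is small and $\partial\log y''/\partial z_j=o(r)$. Put $\theta=y_je^{-x_j}$ and $b=z_{>j}$. Then the map $(z_{\ge j},\log y')\mapsto(\log\theta,b)$ has Jacobian of modulus $(1+o(1))r^{c_j}$. Its image lies in the region
\[|r^{-1}\Log\theta'-\eps_1v|<\delta,\quad|r^{-1}\Log\theta''|<2\delta,\quad|\re b|<\delta,\quad|b|<1.\]
Using Haar measure for $\theta$, this region has volume comparable to $(\delta r)^{t_j+c_j}\delta^{e_j}$.

Choose an internal subset of these points with at least half their measure. Thicken it very slightly so that it is open, and call its points \emph{good}. Counted with multiplicity, its image has volume at least a constant times
\[r^{2c_j}\cdot(\delta r)^{t_j}\cdot\delta^{c_j+e_j}D_{j-1}=(\delta r)^{t_j+c_j}\delta^{e_j}D_j.\]
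By Lemma~\ref{volume} the multiplicity is $O(D_j)$. So for all $b$ in a set of measure at least $\kappa_1\delta^{e_j}$, its mean over $\theta$ is at least $\kappa_1D_j$. Fix such a $b$. It suffices to find $\kappa_4D_j$ points of $Y_j$ over $b$ with $\psi_j<A_1+2$ and $|\re z|<\eps$.

Put $\eta=e^{-C_1\eps_1r}$ with $C_1$ large. For $|\zeta-1|=\eta$, the map $\theta_0\mapsto\theta(\zeta)$ changes the coordinates and the Haar measure of our region by factors $1+o(1)$. By Fubini's theorem we can choose $\theta_0$ so that the mean number of good points of $Z$ over the circle $|\zeta-1|=\eta$ is at least $2\kappa_2D_j$. Also $|\theta(\zeta)-1|\le e^{-\eps_1r}$ for $|\zeta|\le\eta$.

\emph{Step 2: moving close to $\theta=1$.} Choose a compact smoothly bounded set $K$ of good points near this circle, for which the mean is still at least $\kappa_2D_j$. On $K$ we have $\Psi<A_1$ and $|\re z|<\eps/4$. Let $\chi$ be a standard cutoff function of $\Psi$ and $\re z$, equal to $1$ on $K$ and supported where $\Psi<A_1+1$ and $|\re z|<\eps/2$. Choose $\Omega$ in the latter set, containing the support.

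By Lemma~\ref{volume} and \eqref{cln}, applied to $\Psi^2$ and $|z|^2$, the energy of $\chi$ is at most $C_\eps D_j/r$. Here and below $C_\eps$ may depend on $\eps$ but not on $\eps_1$. By Dirichlet's principle the same bound holds for the function $g$ of Section~\ref{schanuel section}.

Define $\Phi(\zeta)=(\sum g^2)^{1/2}$, summing over the fibre of $\zeta$. By Cauchy--Schwarz its energy on $\C$ is at most that of $g$. The means of any function over the circles of radius $\eta$ about $0$ and $1$ differ by at most a constant times $(\log(1/\eta)\cdot\text{energy})^{1/2}$. For $\Phi$ this is at most $C_\eps(\eps_1D_j)^{1/2}$.

The fibres have $O(D_j)$ points in $K$, so the mean of $\Phi$ on the circle about $1$ is at least $2\kappa_3D_j^{1/2}$. Choose $\eps_1$ with $C_\eps\eps_1^{1/2}\le\kappa_3$. Since $0\le g\le1$, we get
\begin{equation}\label{mean}
\text{the mean of $\textstyle\sum g$ over $|\zeta|=\eta$ is at least }\kappa_3^2D_j.
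\end{equation}

\emph{Step 3: reaching $\theta=1$.} Call a component of $Z\cap\{|\zeta|<\eta\}$ a \emph{disc} if $\zeta$ maps it isomorphically onto $|\zeta|<\eta$, and $z$ and $\Psi$ vary by less than $\eps/4$ on it. A disc meeting $\Omega$ contains one of the required points, and contributes at most $1$ to \eqref{mean}. Let $Z'$ be the union of the other components. By Proposition~\ref{schanuel} and Corollary~\ref{discs}, $\nu(Z')=o(D_j/r)$.

Let $\eta'=e^{-C_2r}$, with $C_2$ so large that each point of $\Omega$ with $|\zeta|\le\eta'$ lies on a graph over $|\zeta|\le\eta'$ on which $z$ and $\Psi$ vary infinitesimally. Each such graph also contains one of the required points. Let $u$ be $\log^+(\eta/|\zeta|)-\log^+(\eta'/|\zeta|)$ on $Z'$, and $0$ elsewhere. It vanishes on $K$. By the identity in \eqref{jensen}, the contributions of $Z'$ to the means of $\sum g$ over $|\zeta|=\eta$ and over $|\zeta|=\eta'$ differ by a constant times
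\[\int u\,d\nu\le C_2r\,\nu(Z')=o(D_j).\]
So there are at least $\kappa_3^2D_j/2$ of the required points.
\end{proof}

\section{Proofs of the main theorems}\label{proofs section}

\begin{proof}[Proof of Theorem~\ref{eac theorem}]
By Proposition~\ref{induction} for $j=s$, and transfer, $U_s$ meets $\Gamma^n$. Since $U_s$ can be arbitrarily small, the intersection is Zariski dense. If $V$ is simple and $d\le2$, then \eqref{c<d} gives $c(B)\le1\le a(B)$ for $0<\dim B<n$. So $V$ is fibrewise rotund.
\end{proof}

For Theorem~\ref{qm theorem} we use the predimension
\[\delta(B/A)=\td(B/A)+\td(e^B/e^A)-\ldim_\Q(B/A)\]
on $\Q$-subspaces $A\subs B$ of $\C$ with $B/A$ finite-dimensional. Call $A$ \emph{strong} if $\delta(B/A)\ge0$ for all such $B$, and \emph{closed} if $\delta(B/A)>0$ whenever $B\ne A$. Subfields closed under the exponential algebraic closure $\ecl$ are closed in this sense, and every countable set lies in a countable one \cite[Section~3.2]{Blur}. Fix such a countable subfield $k$. From now on all subspaces contain $k$.

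The function $\delta$ is additive and submodular, and a single element contributes at most $1$. So the usual predimension arguments apply (see \cite[Section~4]{BK}). A finite-dimensional extension of a strong subspace has a smallest strong extension, its \emph{hull}, which is again finite-dimensional. The closed subspaces form a pregeometry $\cl$, whose dimension function $\dim_{\cl}$ is $\delta$ of the hull. We have $\cl(\emptyset)=k$, and closures of countable sets are countable. If $H$ is closed, both $H$ and $e^H\cup\{0\}$ are algebraically closed fields.

An \emph{isomorphism} $f:A\to A'$ is a linear bijection fixing $k$ which extends to a field isomorphism $\Q(A)\to\Q(A')$, and for which $e^a\mapsto e^{f(a)}$ extends to a field isomorphism $\Q(e^A)\to\Q(e^{A'})$.

Let $u$ be linearly independent over a closed $H$. The locus of $e^u$ lies in no coset of a proper subtorus, so the fundamental group of its smooth part has image of finite index in that of the torus. Hence, after dividing $u$ by an integer, the preimages of this locus under all power maps are irreducible. Call such a $u$ a \emph{good basis}. The isomorphism type of $H+\langle u\rangle$ over $H$ is then determined by the two loci of $u$ and $e^u$.

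\begin{prop}\label{extend}
Let $H,H'$ be countable and closed, let $A,A'$ be strong and finite-dimensional over them, and let $f:A\to A'$ be an isomorphism with $f(H)=H'$. Then for each strong finite-dimensional extension $B$ of $A$, $f$ extends to an isomorphism from $B$ onto a strong subspace.
\end{prop}
\begin{proof}
We may assume $B$ is a minimal proper strong extension. Take a good basis $(a,b)$ of $B$ over $H$, with $a$ a basis of $A$. Let $n$ be the length of $b$, and put $a'=f(a)$.

Suppose $\delta(B/A)>0$. As $B$ is the hull of $A$ and any one new element, $n=1$ and $\delta(B/A)=1$. Send $b$ to any element outside $\cl(A')$.

Now suppose $\delta(B/A)=0$. Let $X$ and $W$ be the loci of $b$ and $e^b$ over the algebraic closures of $\Q(A)$ and $\Q(e^A)$, transported by extensions of the two field isomorphisms. It suffices to find $b'\in X$, linearly independent over $A'$, with $e^{b'}\in W$. For then $b'$ and $e^{b'}$ are generic, because $A'$ is strong, and $A'+\langle b'\rangle$ is strong. If $n=1$ then $X$ or $W$ is a point outside $A'$ or $e^{A'}$, and the other is the whole group, so $b'$ exists. If $n\ge2$, then $X\times W$ is simple by the minimality of $B$.

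Let $\tilde X$ and $\tilde W$ be the transported loci of $(a,b)$ and $(e^a,e^b)$ over $H$ and $e^H$, and let $c$ be the function attached to $\tilde W$. Since $H$ is closed, the image of $\tilde X$ under $x_M$ has dimension greater than $c(M)$ for every subspace $M\ne0$. Take $\tilde W^\circ$ as in Lemma~\ref{flats}(1). Let $\tilde X^\circ$ be the open set on which the fibres of $x_M$ have their generic dimension for each of the finitely many cyclic flats $M$. These sets can be taken to be defined over $e^{H'}$ and $H'$ respectively. So Theorem~\ref{eac theorem} gives $b'\in X$ with $e^{b'}\in W$ such that $u=(a',b')\in\tilde X^\circ$ and $e^u\in\tilde W^\circ$.

Let $M=\{m:m\cdot u\in H'\}$. Since $A'$ is strong,
\[\td(u/H')+\td(e^u/e^{H'})\ge\dim\tilde X+\dim\tilde W-\dim M.\]
The second term is at most $\dim\tilde W-t(M)$. So the fibre of $x_M$ on $\tilde X$ has codimension at most $c(M)$ at $u$. By Lemma~\ref{flats}(3), the fibre of $x_{M^*}$ has codimension at most $c(M^*)$ there. The choice of $\tilde X^\circ$ forces $M^*=0$. Then $c(M)=0$, so $x_M$ is constant on $\tilde X$, and $M=0$. Thus $b'$ is independent over $A'$.
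\end{proof}

\begin{fact}[\cite{BHHKK}, with {\cite[Theorem~3.3]{OQMEC}}]\label{excellence}
Let $M$ be a structure in a countable language, with an infinite-dimensional pregeometry in which finite sets have countable closure. Write $\equiv$ for equality of quantifier-free types. Suppose that:
\begin{enumerate}
\item whether $a\in\cl(b)$ depends only on the quantifier-free type of $(a,b)$;
\item if $H\equiv H'$ are countable and closed, $a\notin H$ and $a'\notin H'$, then $Ha\equiv H'a'$;
\item if $H,H'$ are countable and closed, or empty, $Hb\equiv H'b'$ for finite tuples $b,b'$, and $a\in\cl(Hb)$, then $Hba\equiv H'b'a'$ for some $a'$.
\end{enumerate}
Then every permutation of a basis of $M$ extends to an automorphism.
\end{fact}

\begin{proof}[Proof of Theorem~\ref{qm theorem}]
Call two finite tuples from $\C$ equivalent if one is taken to the other by an isomorphism between strong subspaces finite-dimensional over $k$. By the existence of good bases there are countably many classes. Give $\C$ a predicate for each. Conditions (1) and (2) of Fact~\ref{excellence} follow from the description of $\dim_{\cl}$ by hulls. Condition (3) over the empty set is Proposition~\ref{extend} with $H=k$.

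For (3) over closed sets, it suffices by Proposition~\ref{extend} to extend the given map $Hb\to H'b'$ to an isomorphism of hulls. Let $u$ be a good basis over $H$ of the hull of $Hb$. Choose a strong $A\subs H$, finite-dimensional over $k$, such that the two loci of $u$ are defined over $\Q(A)$ and $\Q(e^A)$, and $b$ lies in $B=A+\langle u\rangle$. Then $\delta(B/A)=\dim_{\cl}(b/H)$, and so $B$ is strong. By the equality of types and Proposition~\ref{extend}, the map $Ab\to A'b'$ extends to an isomorphism $f$ from $B$ onto a strong $B'$. Now
\[\delta(B/A)=\dim_{\cl}(b'/H')\le\delta(B'+H'/H')\le\delta(B'/B'\cap H')\le\delta(B'/A'),\]
so all these are equal. The last equality puts $f^{-1}(B'\cap H')$ inside $\cl(A)\cap B=A$, so $B'\cap H'=A'$. The middle one then shows that the two loci of $f(u)$ over $H'$ correspond to those of $u$ over $H$. The first shows that $B'+H'$ is strong. This gives the required isomorphism.

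So each permutation of a basis extends to an automorphism $\alpha$ of this structure. It is a field automorphism fixing $k$, and $\beta(e^z)=e^{\alpha(z)}$ defines a field automorphism of the second sort fixing $e^k$. A basis has cardinality $2^{\aleph_0}$, which gives the number of automorphisms. Any two elements outside $k$ are both independent from a third, so they lie in one orbit. Hence the complements of $k$ and of $e^k\cup\{0\}$ are single orbits. As $k$ can be chosen to contain any countable set of parameters and their logarithms, $\Ctwo$ is quasiminimal.
\end{proof}

\section{Final remarks}\label{remarks section}

When the two sorts are identified, the varieties arising in Proposition~\ref{extend} are still simple, but need not be products. Theorem~\ref{eac theorem} leaves out exactly those which are not fibrewise rotund. By \eqref{c<d} they have $d\ge3$ and $n\ge4$. A typical example is
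\[x_2=\sqrt2\,x_1,\quad x_3=y_1,\quad x_4=y_2,\quad y_3+y_4=1.\]
This one reduces to an equation in a single variable, but it shows the difficulty. Some coordinates are exponentials of others, so one should expect scales which are not powers of a single $R$. An extension of Sections~\ref{scales section} and~\ref{real section} to such scales seems to be the main thing needed for Conjecture~\ref{qm conj}.

Removing simplicity appears to be a problem of another kind. Fix $\lambda\in\C^\times$ and consider the variety in $G^5$ given by
\[x_1=2ix_2,\quad y_1=\frac{1+ix_2}{1-ix_2},\quad x_3=y_2+y_2^{-1},\quad x_4=y_3+y_3^{-1},\quad x_5=\lambda(y_4+y_4^{-1}).\]
It is rotund, and no $m\cdot x$ or $y^m$ with $m\ne0$ is constant on it. So exponential-algebraic closedness predicts a dense set of points on $\Gamma^5$. That would imply that $\lambda\cosh(2\cosh(2\cosh z))\notin\pi i\Z$ for infinitely many roots of $\tan z=z$, which is an arithmetic statement about particular numbers. Simplicity avoids such questions, because every proper subsystem has a positive-dimensional set of solutions. As Section~\ref{proofs section} shows, quasiminimality does not depend on them.

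\end{document}
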